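\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{introA}{Theorem \ref{th:main}}
\newtheorem*{introB}{Corollary \ref{cor:euler}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title[Four stabilizations suffice]{Generalized complex four-manifolds:\\ four stabilizations suffice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed four-manifold with four copies of $S^2\times S^2$ among its connected summands admits a generalized complex structure if and only if it admits an almost complex structure. Nothing is assumed about the remaining summand. Hence every closed oriented four-manifold becomes generalized complex after connected sum with four or five copies of $S^2\times S^2$. The structures are of symplectic type away from some tori and two surfaces of high genus, along which the anticanonical section vanishes to high order.
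\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Generalized complex structures \cite{Hi,Gu} have complex and symplectic structures as their two extreme cases. A generalized complex manifold is almost complex, and the basic existence problem is to decide how far the converse holds. The problem is sharpest in dimension four, where many almost complex manifolds are known to be neither complex nor symplectic. The following four-manifolds are known to be generalized complex:
\begin{enumerate}
\item $\#n\,\cc P^2\#m\,\overline{\cc P^2}$ for $n$ odd \cite{CG09};
\item those obtained from a symplectic manifold by surgeries along disjoint symplectic tori of self-intersection zero \cite{CG07,To,GH};
\item connected sums of copies of $S^1\times S^3$ with copies of $S^2\times S^2$, or of $\cc P^2$ and $\overline{\cc P^2}$, provided $b_2^+-b_1$ is odd and the Euler characteristic is non-negative \cite{CKW}.
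\end{enumerate}
All these structures are \emph{stable}: the anticanonical section vanishes transversely, or with normal crossings. Cavalcanti, Klaasse and Witte suggest in \cite{CKW} that the condition on the Euler characteristic in (3) reflects their method. In the other direction, Cavalcanti and Wensink \cite{CW} recently found almost complex four-manifolds which carry neither a stable structure nor one of constant type.

Each construction above starts from pieces chosen for the purpose. In this paper we start from an arbitrary four-manifold, and show that it is a bounded distance away from being generalized complex.

\begin{introA}
Let $N$ be any closed connected orientable four-manifold. Then $N\#4(S^2\times S^2)$ admits a generalized complex structure if and only if it admits an almost complex structure.
\end{introA}

The point is that the number four does not depend on $N$. It is insensitive to the fundamental group, the Euler characteristic, the signature and the smooth structure, and no blow-ups are needed, so spin manifolds are included. Any obstruction to generalized complex structures on almost complex four-manifolds must therefore disappear after four stabilizations. The theorem removes the restriction on the Euler characteristic in (3) once there are enough summands, at the price of stability. It also has the following consequence, whose symplectic analogue fails for every constant by a theorem of Kotschick \cite{Ko}.

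\begin{introB}
Every finitely presented group $\pi$ is the fundamental group of a closed generalized complex four-manifold with Euler characteristic at most $q(\pi)+10$, where $q(\pi)$ is the least Euler characteristic of a closed oriented smooth four-manifold with fundamental group $\pi$.
\end{introB}

As in \cite{CKW}, our structures are twisted by a closed three-form. They are not stable. We do not know whether four is the best constant, and we do not decide the existence problem for manifolds without such summands.

The proof has a geometric half and a topological half. The geometric half is a filling theorem (Theorem \ref{th:filling}). It says that a symplectic manifold with a suitable circle action near its boundary can be closed up, as a generalized complex manifold, by \emph{any} semi-free circle manifold whose fixed set is a pair of surfaces of equal genus at least two and self-intersection $-2$. The genus can be arbitrarily large, and it absorbs the complexity of $N$. The topological half cuts $N\#4(S^2\times S^2)$ into two such pieces, starting from a trisection of $N$.

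Several ingredients come from earlier work. The torus surgery is due to Cavalcanti--Gualtieri \cite{CG07} and Goto--Hayano \cite{GH}. Our model near a surface of higher genus is a relative of McDuff's domains with disconnected contact boundary \cite{Mc}. Invariant symplectic forms are built as in \cite{FV}, using Calabi's notion of transitivity \cite{Ca}. Lemma \ref{lem:braid} is a variant of Alexander's braiding trick. Proposition \ref{prop:decomp} is a version of the trade of cusps for Lefschetz singularities \cite{Le,BS}.

\vskip6pt
\noindent{\bf Organisation of the paper.}
In Section \ref{sec:poles} we produce generalized complex structures from symplectic forms with poles. In Section \ref{sec:filling} we prove the filling theorem. In Section \ref{sec:bundles} we describe four-manifolds by Lefschetz fibrations and handlebody bundles. In Section \ref{sec:stab} we use this description to prove Theorem \ref{th:main}, and in Section \ref{sec:examples} we give examples.

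\section{Symplectic forms with poles}\label{sec:poles}

In this section we reduce the construction of generalized complex structures to that of singular symplectic forms, and describe the two singularities that we will use.

\subsection{Generalized complex structures}
A generalized complex structure on $M$, twisted by a closed three-form $H$, is determined by its canonical line bundle in $\wedge^\bullet T^*_{\cc}M$ \cite{Gu}. A line bundle arises in this way when its local generators $\rho$ are pure spinors, pair nontrivially with their conjugates, and have involutive annihilator. The last condition is closed, and holds wherever $d\rho+H\wedge\rho=0$. A generalized complex manifold is almost complex. If it is of symplectic type on a dense open set, the almost complex structure can be chosen to induce the symplectic orientation.

\begin{definition}
A \textbf{symplectic form with poles} on a four-manifold $M$ is a symplectic form $\omega$ on the complement of a compact embedded surface $D$, such that for some complex structure near $D$ we have
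\[
\omega=\omega_0+\Im\Omega .
\]
Here $\omega_0$ is a smooth closed real $(1,1)$-form, and $\Omega$ is a meromorphic two-form without zeros whose polar set is $D$.
\end{definition}

\begin{lemma}\label{lem:gcs}
A four-manifold carrying a symplectic form with poles has a generalized complex structure, of symplectic type on $M\setminus D$ and of complex type on $D$.
\end{lemma}

\begin{proof}
Let $B=\chi\Re\Omega$, where $\chi$ is a cut-off function equal to $1$ near $D$. Then $H=-dB$ vanishes near $D$, so it is smooth on $M$. On $M\setminus D$ the spinor $\rho=e^{B+i\omega}$ satisfies $d\rho+H\wedge\rho=0$. Near a point of $D$ write $\Omega=du\wedge dw/f$ with $f$ holomorphic. Then
\[
f\rho=e^{i\omega_0}(f+du\wedge dw)
\]
is smooth, and along $D$ it equals $du\wedge dw$, the spinor of the complex structure. So the line spanned by $\rho$ extends over $D$ and has the required properties.
\end{proof}

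\subsection{Tori}
The next lemma is the surgery of \cite{CG07,GH}. We include the proof in our language.

\begin{lemma}\label{lem:torus}
Let $\omega$ be a symplectic form with poles on $M$, and let $T\subset M\setminus D$ be a symplectic torus with trivial normal bundle. Remove a tubular neighbourhood of $T$ and glue in $T^2\times D^2$ in any way. The resulting manifold has a symplectic form with poles which equals $\omega$ outside a small neighbourhood of $T$.
\end{lemma}

\begin{proof}
A punctured neighbourhood of $T$ is $(s_0,0)\times T^3$ with $\omega=ds\wedge\alpha_0+\sigma$. Here $\alpha_0$ and $\sigma$ are constant forms on $T^3$, and the kernel of $\sigma$ is the meridian direction. The new manifold depends only on the new meridian $\mu\in H_1(T^3)$, and we may assume $\mu\notin\ker\sigma$. Then there is a constant form $\alpha$ with $\alpha(\mu)=0$ and $\alpha\wedge\sigma=\alpha_0\wedge\sigma$. Extend $\omega$ to $(s_0,\infty)\times T^3$ as $ds\wedge\alpha_s+\sigma$, where $\alpha_s$ moves along the segment from $\alpha_0$ to $\alpha$ and is eventually constant.

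Write $T^3=S^1\times T^2$ with $\partial_\theta=\mu$, and $\sigma=d\theta\wedge\beta+\omega_0$ with $\beta$ and $\omega_0$ pulled back from $T^2$. Then $\alpha\wedge\beta\neq0$, so $\beta-i\alpha$ is holomorphic for a complex structure on $T^2$. With $z=e^{-s+i\theta}$ we get, for large $s$,
\[
\omega=\omega_0+\Im\Big(\frac{dz}{z}\wedge(\beta-i\alpha)\Big).\qedhere
\]
\end{proof}

\subsection{Curves of higher genus}
Let $C$ be a compact Riemann surface of genus $G\geq2$. Choose a Hermitian holomorphic line bundle $\mathcal L\to C$ with $\mathcal L^{G-1}\cong K_C^{-1}$. It has degree $-2$. On its total space let $\varrho$ be the squared norm, $\Theta$ the Chern connection form, $\xi$ the generator of the fibre rotations and $u$ a local fibre coordinate. For $A$ large the closed $(1,1)$-form $\omega_A=d(\varrho\Theta)+A\,\mathrm{vol}_C$ is positive on $\{\varrho\le1\}$. For a holomorphic one-form $\gamma$ on $C$, the form $\gamma\wedge du/u$ does not depend on the choice of $u$, and we put
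\[
\omega_{A,\gamma}=\omega_A+\Im\Big(\gamma\wedge\frac{du}{u}\Big).
\]
This form is invariant under rotations, and $-\iota_\xi\omega_{A,\gamma}=d\varrho+\Re\gamma$.

\begin{lemma}\label{lem:curve}
The form $\omega_{A,\gamma}$ is symplectic on $\{0<\varrho\le1\}$. It can be changed, in an arbitrarily small neighbourhood of the zero section, into a symplectic form with poles along $C$.
\end{lemma}

\begin{proof}
For any $(2,0)$-form $\Psi$ we have $(\omega_A+\Im\Psi)^2=\omega_A^2+(\Im\Psi)^2>0$, which proves the first claim. The canonical bundle of the total space is the pull-back of $K_C\otimes\mathcal L^{-1}\cong\mathcal L^{-G}$. So there is a meromorphic two-form $\Omega$, locally equal to $du\wedge dw/u^G$. It is homogeneous of degree $1-G\neq0$, hence $\Omega=d\lambda$ off $C$. Let $\chi$ be a cut-off function equal to $1$ near $C$, and consider
\[
\omega_{A,\gamma}+\varepsilon\Im d(\chi\lambda).
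\]
For small $\varepsilon>0$ it is symplectic on the support of $d\chi$, and where $\chi=1$ it is symplectic by the first observation. Finally $\gamma\wedge du/u+\varepsilon\Omega=(\varepsilon+O(u))\,\Omega$ has no zeros near $C$.
\end{proof}

\section{Fillings with circle symmetry}\label{sec:filling}

In this section we prove the filling theorem. We construct one filling by hand, and reach all the others from it by surgeries along symplectic tori.

\subsection{Transitive one-forms}
Consider a principal circle bundle over a three-manifold $Y$, with generator $\xi$ and connection form $\Theta$. An invariant two-form on the total space can be written as
\begin{equation}\label{eq:inv}
\omega=\eta\wedge\Theta+\sigma,\qquad \eta=-\iota_\xi\omega,
\end{equation}
with $\eta$ and $\sigma$ forms on $Y$. It is closed if and only if $d\eta=0$ and $d\sigma=\eta\wedge d\Theta$. We orient $Y$ so that $\omega^2>0$ means $\eta\wedge\sigma>0$.

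\begin{definition}
Let $\eta$ be a closed nowhere vanishing one-form on a compact connected three-manifold $Y$. A curve is \textbf{positive} if $\eta$ is positive on its velocity. We call $\eta$ \textbf{transitive} if every interior point lies on a positive loop in the interior.
\end{definition}

A positive knot has a neighbourhood $S^1\times D^2$ on which $\eta$ is a positive multiple of $d\phi$, where $\phi$ is the coordinate on $S^1$. Any two points of this neighbourhood are joined by positive paths in both directions. By connectedness, the same holds for any two interior points of $Y$ when $\eta$ is transitive. If $\omega$ is as in \eqref{eq:inv}, the preimage of a positive knot is a symplectic torus with trivial normal bundle.

\begin{example}\label{ex:trans}
Let $\beta$ be a closed one-form on a compact connected surface $S$. Suppose every interior point lies on a piecewise smooth interior loop along which $\beta\geq0$ and $\int\beta>0$. Then $dh+\beta$ is transitive on the product of $S$ with an interval with coordinate $h$: follow such a loop, letting $h$ fall slowly along an arc where $\beta>0$ and rise slowly elsewhere. We will use two cases.
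\begin{itemize}
\item $\beta=f(x)\,dx$ is supported in a non-separating annulus $S^1\times[0,1]$, where $x$ is the second coordinate and $f\geq0$ is a nonzero bump function.
\item $S$ is a Riemann surface and $\beta=\Re\gamma$, where $\gamma$ is a positive multiple of the pull-back of $dw$ under a branched covering $S\to\cc/\zz^2$. Here the loops are found in the preimages of horizontal circles.
\end{itemize}
\end{example}

\begin{lemma}\label{lem:braid}
Let $\eta$ be transitive on $Y$ and let $L$ be a link in the interior. There are a link $L_1\supset L$, a positive link $K$, and a diffeomorphism between the exteriors of $L_1$ and $K$ which is the identity near $\partial Y$. Given a circle bundle over $Y$, this diffeomorphism lifts to a bundle isomorphism which is the identity near $\partial Y$.
\end{lemma}

\begin{proof}
After an isotopy, $L$ is piecewise smooth, each edge is positive or negative, and no two negative edges are adjacent. By transitivity, the reverse of each negative edge extends to a positive loop. In general position these loops are disjoint knots, each meeting $L$ only in its own edge.

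Take a thin neighbourhood $S^1\times D^2$ of one of them, with $\eta$ a multiple of $d\phi$. After a small isotopy, $L$ meets it in the graph $\phi=f(x)$ of a function on a diameter $-1\le x\le1$ of $D^2$. This function increases near the ends, and $f(1)-f(-1)>-2\pi$. Pick points $z_+$ and $z_-$ on the two sides of the diameter. There is a smooth map
\[
\chi\colon D^2\setminus\{z_+,z_-\}\to\rr/2\pi\zz
\]
which vanishes near $\partial D^2$, winds once along the diameter, and satisfies $(f+\chi)'>0$ there. The map $(\phi,z)\mapsto(\phi+\chi(z),z)$ is a diffeomorphism of the complement of the two positive knots $S^1\times\{z_\pm\}$, and it makes the arc of $L$ positive. It lifts, because circle bundles over solid tori are trivial. Do this for every negative edge, and add all the knots $S^1\times\{z_\pm\}$ to the link.
\end{proof}

\subsection{The filling theorem}

\begin{definition}
A compact symplectic four-manifold $(X,\omega)$ has \textbf{transitive boundary} if the following two conditions hold. A collar of $\partial X$ carries a free circle action preserving $\omega$. The quotient of this collar can be attached to the outside of a compact connected oriented three-manifold $Y_0$, with $\partial Y_0=\partial X/S^1$, so that $\eta=-\iota_\xi\omega$ extends to a transitive form on $Y_0$.
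\end{definition}

We allow $X$ and $Y_0$ to have corners, which play no role below.

\begin{theorem}\label{th:filling}
Let $X$ be a compact symplectic four-manifold with transitive boundary. Let $U$ be a compact connected oriented four-manifold with a semi-free circle action, with $\partial U=-\partial X$ equivariantly. Suppose the fixed set of $U$ consists of two connected surfaces, both of genus $G\geq2$ and self-intersection $-2$. Then $X\cup U$ carries a symplectic form with poles inducing its orientation.
\end{theorem}

\begin{proof}
\textbf{A model orbit space.} Let $C$ be a branched cover of $\cc/\zz^2$ of genus $G$, and let $Y_1=C\times[0,1]$ carry the transitive form $dh+\Re\gamma$ of Example \ref{ex:trans}. Choose a positive knot in $Y_0$, and a positive knot in $Y_1$ on which $h$ is constant. Rescale $\gamma$ so that the two knots have the same period. Remove thin neighbourhoods $S^1\times D^2$ of the knots and glue the boundary tori, matching the coordinates $\phi$ and respecting orientations. We obtain a three-manifold $Y$ with a closed nowhere vanishing form $\eta$. It is transitive, since positive loops can be pushed off the two knots.

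The boundary of $Y$ consists of $\partial Y_0$ and two copies of $C$, and so does the boundary of $Y_U=U/S^1$. Identify neighbourhoods of the two fixed surfaces of $U$ with neighbourhoods of the zero section of $\mathcal L\to C$. On the first let the circle act in the standard way and put $h=\varrho$. On the second let it act in the opposite way and put $h=1-\varrho$. This identifies collars of $\partial Y$ and $\partial Y_U$, preserving orientations.

Away from the fixed surfaces, $U$ is a circle bundle over $Y_U$. Its total degree on the boundary is zero, so the bundle over the collars extends over $Y$ as well. In this way we get a circle manifold $U_0$ with orbit space $Y$, which agrees with $U$ near the boundary and near the fixed surfaces.

\textbf{A symplectic form on the model.} We have the form $\omega$ on the collar in $X$. Near the two fixed surfaces we take $\omega_{A,\gamma}$ and $\omega_{A',-\gamma}$. All three have the shape \eqref{eq:inv} with the given $\eta$. Fix a connection $\Theta$ on $U_0$, and let $Y'$ be $Y$ with thin collars of the two copies of $C$ removed. The form $\sigma$, known near $\partial Y'$, extends to a solution of $d\sigma=\eta\wedge d\Theta$ if and only if
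\[
\int_{\partial Y'}\sigma=\int_{Y'}\eta\wedge d\Theta .
\]
Increasing $A$ lowers the left side and increasing $A'$ raises it, so we can arrange equality.

The set where $\eta\wedge\sigma\le0$ is a compact subset of the interior. Each of its points lies on a positive knot. In a neighbourhood $S^1\times D^2$ of such a knot, the pull-back of a bump two-form on $D^2$ is a closed form $\tau$ with $\eta\wedge\tau\geq0$, with strict inequality along the knot. Adding large multiples of finitely many such forms to $\sigma$ makes $\eta\wedge\sigma$ positive everywhere. So $\omega$ extends to a symplectic form on $X\cup U_0$ minus the fixed surfaces, invariant on $U_0$.

\textbf{From the model to $U$.} Two compact connected oriented three-manifolds with the same boundary are related by surgery on a link. This is the relative Lickorish--Wallace theorem: they are cobordant relative to the boundary, and one-handles and three-handles can be traded for two-handles. So there are links $L\subset Y$ and $L'\subset Y_U$ whose exteriors are diffeomorphic by a map extending our identification of collars.

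The two circle bundles over this exterior differ by a class in degree two cohomology relative to $\partial Y$. This class vanishes on the boundary tori of the link, where both bundles are trivial. It is therefore dual to a closed one-manifold, which we add to $L$ and $L'$. The bundles over the exteriors are then isomorphic relative to $\partial Y$. By Lemma \ref{lem:braid}, after enlarging both links again, we may replace $L$ by a positive link.

Thus $X\cup U$ is obtained from $X\cup U_0$ by surgeries along disjoint symplectic tori with trivial normal bundle. Apply Lemma \ref{lem:curve} in neighbourhoods of the fixed surfaces which miss these tori, and then apply Lemma \ref{lem:torus} to each torus.
\end{proof}

\section{Lefschetz fibrations and handlebody bundles}\label{sec:bundles}

In this section we write a four-manifold as the union of a Lefschetz fibration and a handlebody bundle over the circle. We then trade the monodromy of this bundle for genus in the base.

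\subsection{The handlebody}
For $g\geq6$ let $\Gamma$ be the directed graph with vertices $v_0,v_1,v_2$ and the following edges:
\begin{itemize}
\item $e_1$ and $e_2$ from $v_1$ to $v_0$, and $f_1$ from $v_0$ to $v_1$;
\item $e_3$ and $f_2$ from $v_2$ to $v_0$;
\item loops $e_4,\dots,e_g$ at $v_0$.
\end{itemize}
Thicken $\Gamma$ to a handlebody $V$ of genus $g$, with a ball $B_i$ for each vertex $v_i$ and a one-handle $D^2\times[-1,1]$ for each edge. On each handle we write $h$ for the second coordinate, which increases along the edge, and $\theta$ for the angle in $D^2$. We choose $\theta$ so that $dh\wedge d\theta$ is positive on $F=\partial V$.

Each edge gives a cooriented meridian $\partial D^2\times\{0\}$, which we denote by the same letter. The edges outside any maximal tree form a cut system of $V$. The standard one is $e_1,\dots,e_g$, and we let $x_1,\dots,x_g$ be the dual generators of $\pi_1(V)$. Note that $f_1$ is a band sum of $e_1$ and $e_2$, and that $f_2$ is parallel to $e_3$ with the opposite coorientation.

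Fix a disc $\Delta\subset F\cap B_0$. Let $\mathcal H$ be the group of isotopy classes of diffeomorphisms of $V$ which fix $\Delta$ pointwise. For $g\geq3$ its abelianization is $\zz/2$, by Wajnryb's presentation \cite{Wa}; see \cite[Section 2]{IS}. Hence the commutator subgroup is the kernel of $\det\colon\mathcal H\to\{\pm1\}$, the determinant of the action on $H_1(V)$.

\begin{proposition}\label{prop:decomp}
Let $N$ be a closed connected oriented four-manifold. For some $g\geq6$ there is a Lefschetz fibration $X_+\to D_0$ over a disc, with fibre $F$ and positively oriented critical points, such that:
\begin{enumerate}
\item the vanishing cycles are non-separating and disjoint from $\Delta$;
\item the total monodromy extends to an element $\varphi\in\mathcal H$ with $\det\varphi=1$;
\item $N$ is the union of $X_+$ and the mapping torus of $\varphi$ on $V$;
\item $x_1,\dots,x_g$ generate $\pi_1(N)$, and $x_1,\dots,x_4$ are trivial there.
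\end{enumerate}
\end{proposition}

\begin{proof}
Take a trisection of $N$ \cite{GK}, with central surface $F$ and handlebodies $V_1,V_2,V_3$. For each $i$ modulo $3$ there are cut systems $(a_j)$ of $V_i$ and $(b_j)$ of $V_{i+1}$ such that each pair $a_j,b_j$ is either equal or dual, and different pairs are disjoint. For a dual pair, twisting along one of the curves $c_j=a_j\pm b_j$ takes $a_j$ to $b_j$. Both signs of Dehn twist can be achieved in this way, and we choose the sign that is the monodromy of a positive critical point.

Divide $D_0$ into three sectors, and put critical points with vanishing cycles $c_j$ over the $i$-th sector. The monodromy along the outer arc of this sector takes $V_i$ to $V_{i+1}$, so $\partial X_+$ bounds a handlebody bundle over the circle. The resulting closed manifold is cut into three pieces by copies of $V_1,V_2,V_3$. The $i$-th piece is $V_i\times[0,1]$ with two-handles attached along the $c_j$. Since $c_j$ meets $a_j$ once and misses the other curves of the cut system, each two-handle cancels a one-handle. So we have a trisection with the original diagram, and the manifold is $N$. Take $V=V_1$ and choose $\Delta$ away from the vanishing cycles. The group $\pi_1(V)$ surjects onto $\pi_1(N)$, as in any trisection.

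Stabilizing the trisection adds three handles to $V$, whose generators are trivial in $\pi_1(N)$. Each carries two vanishing cycles, whose twists act on homology by $a\mapsto\pm b\mapsto-a$. So a stabilization changes the sign of $\det\varphi$. After two or three stabilizations we have $\det\varphi=1$, and we let $e_1,\dots,e_4$ be meridians of four of the new handles.
\end{proof}

\subsection{Admissible mapping classes}

\begin{definition}
An element $u\in\mathcal H$ is \textbf{admissible} if it takes the cut system outside some maximal tree of $\Gamma$ to the cut system outside some maximal tree, preserves their coorientations, and fixes at least one of $e_4,\dots,e_g$.
\end{definition}

We represent an admissible class by a diffeomorphism which takes the handles of the first cut system to those of the second by the identity of $D^2\times[-1,1]$.

The group $\mathcal H$ acts transitively on ordered cooriented cut systems. So it contains elements $\sigma_{jl}$ exchanging $e_j$ and $e_l$, an element $\rho_1$ taking $e_1$ to $f_1$, and an element $\rho_2$ taking $e_3$ to $f_2$, each fixing the remaining standard curves. These are admissible because $g\geq6$. We call them the \textbf{basic} elements.

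\begin{lemma}\label{lem:generate}
The admissible elements generate $\mathcal H$.
\end{lemma}

\begin{proof}
Elements fixing all of $e_1,\dots,e_g$ with their coorientations are admissible. Together with the $\sigma_{jl}$ and $\rho_2$ they generate the stabilizer of the standard cut system, regarded as unordered and unoriented.

It is classical that any two cut systems of $V$ are related by handle slides. This remains true for isotopy classes in $F\setminus\Delta$, since moving a curve across $\Delta$ amounts to sliding its other side over both sides of every other curve. A handle slide is specified by an arc in the planar surface obtained by cutting $F$. So the stabilizer acts transitively on the slides of the standard system. One such slide is realized by $\rho_1$, and the lemma follows.
\end{proof}

Let $\psi$ be the diffeomorphism of $V$ which twists the middle of the handle $e_g$ four full times, by rotating the discs $D^2\times\{h\}$. The direction of the twist will be chosen in Section \ref{sec:action}.

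\begin{lemma}\label{lem:bundle}
There are a compact oriented surface $P$ with two boundary circles $\partial_-P$ and $\partial_+P$, disjoint arcs $\delta_1,\dots,\delta_k$ with endpoints on $\partial_+P$ which cut $P$ into an annulus, and a $V$-bundle $E\to P$ containing $\Delta\times P$, with the following properties.
\begin{enumerate}
\item The monodromy along $\partial_-P$ is $\varphi$.
\item Over $\partial_+P$ the bundle is trivialized, except for a jump by $\psi$ just before a base point $t_0$. The fibre over $t_0$ is identified with $V$ as in Proposition \ref{prop:decomp}.
\item In this trivialization, the transport along $\delta_i$ is an admissible diffeomorphism $u_i$.
\item Every basic element occurs among the $u_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The element $\psi^{-1}\varphi$ has determinant one, so it is a product of commutators. By Lemma \ref{lem:generate} it is a product of admissible elements which can be grouped in mutually inverse pairs. Append $uu^{-1}$ for each basic element $u$.

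Start with the bundle over an annulus with monodromy $\varphi$. On the outer circle choose disjoint arcs, one for each letter of the word, in order. Trivialize the bundle outside these arcs so that the transport across each arc is the corresponding letter, with one additional jump by $\psi$. Glue the arcs in pairs, reversing direction. Since paired letters are inverse, the bundle can be glued compatibly with the trivializations.

If the outer boundary is now disconnected, pick small arcs on two different components, label them by the identity, and glue them too. This reduces the number of components by one. Repeat until one component remains, and let the $\delta_i$ be the glued arcs.
\end{proof}

\section{Stabilizations}\label{sec:stab}

In this section we decompose $N\#4(S^2\times S^2)$ as required by Theorem \ref{th:filling}. We first build a manifold $M_p$ containing a surface whose complement is symplectic, and then correct its topology by surgeries along curves on this surface.

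We will use three standard facts about surgery along circles in oriented four-manifolds; see \cite[Section 5.2]{GS}. Recall that homotopic links in a four-manifold are isotopic.
\begin{enumerate}
\item[(S1)] In $N\#r(S^1\times S^3)$, consider loops obtained from the $r$ standard generators by Nielsen moves and multiplication by elements of $\pi_1(N)$. Surgery along them gives $N$, for any framings, because these moves are realized by handle slides.
\item[(S2)] Perform surgery along $r$ null-homotopic circles in $N$, with belt spheres $F_i$. If the result contains spherical classes $z_i$ of even square with $z_i\cdot F_j=\pm\delta_{ij}$, then it is $N\#r(S^2\times S^2)$. Indeed, each surgery adds a sphere bundle over $S^2$. If one of them is twisted, comparing its section with $z_i$ gives a spherical class of odd square in $N$. In that case the two framings give diffeomorphic manifolds.
\item[(S3)] Let $c$ be a simple closed curve on a fixed surface $\Sigma$ of a semi-free circle action. A neighbourhood of $c$ is $S^1\times[-1,1]\times D^2$, with the circle rotating $D^2$. The action extends over the surgery along $c$, which compresses $\Sigma$ along $c$ and preserves its total self-intersection. If $c$ separates $\Sigma$, the trivialization can be chosen to give one of the two new components any prescribed self-intersection.
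\end{enumerate}

\subsection{A circle action}\label{sec:action}
Let $X_P\to D_0\cup P$ be the union of $X_+$ and the $F$-bundle contained in $E$. Put
\[
N'=X_P\cup E|_{\partial_+P}.
\]
The second piece is the union of the three sets $B_i\times S^1$ and a bundle $R_e$ of one-handles for each edge $e$.

For each $i$ and each edge $e$ in the first cut system of $u_i$, the meridian $e$ sweeps out an annulus over $\delta_i$. Cap it off with discs $D^2\times\{0\}$ in $R_e$ and $R_{u_i(e)}$. This gives $kg$ disjoint spheres in $N'$ with trivial normal bundle. Let $N^*$ be the result of surgery along all of them.

Let $Z_0\subset X_P$ be the section over $D_0\cup P$ given by the centre of $\Delta$.

\begin{lemma}\label{lem:Nstar}
We have $N^*\cong N\#k(S^1\times S^3)$ and $\pi_1(N^*)=\pi_1(N)*\pi_1(Z_0)$.
\end{lemma}

\begin{proof}
The surface $P$ is an annulus with $k$ bands attached, whose cocores are the $\delta_i$. With the annulus in place of $P$, the definition of $N'$ gives $N$. So there is a cobordism from $N$ to $N'$ obtained by attaching the product of $V$ with each band. Decompose $V$ into a ball and the $g$ handles of the first cut system of $u_i$. The product with the band then consists of a five-dimensional one-handle and $g$ two-handles, and the belt spheres of the two-handles are our spheres. Hence $N^*$ is the level just above the one-handles. The bands of $Z_0$ run once over these one-handles.
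\end{proof}

Rotation in $\theta$ acts on each $R_e$. It also acts on the bundle $A_{i,e}\subset X_P$ formed by the annuli $\partial D^2\times[-1,1]$ of the handle $e$ over a thin strip around $\delta_i$. These actions agree, by our choice of the diffeomorphisms $u_i$.

Each of our spheres has an invariant neighbourhood $S^2\times D^2$ in the union of the $R_e$ and $A_{i,e}$, with the circle rotating $S^2$. So the action extends over the pieces $B^3\times S^1$ glued in by the surgery. After the surgery this union has become a disc bundle over its fixed surface $\Sigma^\circ$. The surface $\Sigma^\circ$ consists of the annuli $(\text{edge})\times S^1$, joined by one tube for each sphere. It is connected, because all the basic elements occur among the $u_i$.

Let $F_i=\partial B_i$, and let $N^\circ$ be $N^*$ with the interiors of the three sets $B_i\times S^1$ removed. Let $Q_p$ be a surface of genus $p$ with one boundary circle. Define
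\[
M_p=N^\circ\cup\bigcup_{i=0}^2F_i\times Q_p .
\]
Each sphere $F_i$ has one marked point for each half-edge at $v_i$. The products of the marked points with $Q_p$ are $2g+4$ \textbf{sheets}, which close up $\Sigma^\circ$ to a surface $\Sigma_p\subset M_p$. The disc bundle and its circle action extend over the sheets.

The coordinate $\theta$ trivializes the normal bundle of $\Sigma_p$, except for the jump caused by $\psi$. So $\Sigma_p$ has self-intersection $\pm4$, according to the direction of the twist. We choose the direction so that
\[
\Sigma_p\cdot\Sigma_p=-4 .
\]
Counting incoming and outgoing edges, and choosing the orientation of $\Sigma_p$, we also have $\Sigma_p\cdot F_1=1$ and $\Sigma_p\cdot F_2=\pm2$.

We keep one freedom in reserve. We may twist the gluing of $F_2\times Q_p$ by the loop of rotations of $F_2$ about its two marked points. This changes the normal framings of the two sheets by $+1$ and $-1$, so none of the statements above is affected.

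\subsection{The symplectic piece}
Let $X$ be the complement in $M_p$ of the open disc bundle over $\Sigma_p$. Writing $F_i^\circ=F_i\cap F$, we have
\[
X=\overline{X_P\setminus\textstyle\bigcup A_{i,e}}\ \cup\ \bigcup_{i=0}^2F_i^\circ\times Q_p .
\]
So $X$ maps to the closed surface $\hat P=D_0\cup P\cup Q_p$, and its fibres are copies of $F$ with some annuli removed, or singular fibres of $X_+$.

Let $S$ be the connected surface made of one copy of $Q_p$ for each edge, with the copies for $e$ and $u_i(e)$ joined by a strip for each $A_{i,e}$. Then $\partial X/S^1$ is the boundary of $Y_0=S\times[-1,1]$, with $h$ as second coordinate.

\begin{lemma}\label{lem:sympl}
For $p\geq1$ the manifold $X$ has a symplectic form with transitive boundary.
\end{lemma}

\begin{proof}
Extend the coordinates $(\theta,h)$ slightly beyond the annuli, and extend $S$ slightly beyond its boundary. This gives an invariant collar $\mathcal C$ of $\partial X$. Choose a connection form $\Theta$ on $\mathcal C$ and constants $c$ and $R$. Put $\lambda=(h+c)\Theta$ on $\mathcal C$, and $\lambda=(r^2-R)\,d\vartheta$ on $\Delta\times\hat P$, in polar coordinates on $\Delta$. The second form is singular at $r=0$, but $d\lambda$ is smooth. On both regions $d\lambda$ is positive on the fibres.

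We claim that $\lambda$ extends over each fibre with $d\lambda>0$. By Stokes' theorem, it suffices that $\lambda$ has positive integral over the boundary of each component of the rest of the fibre. Apart from the component adjacent to $\Delta$, the only components that occur are slightly shrunken copies of $F_1^\circ$ and $F_2^\circ$. For these the integral is
\[
2\pi c\,(\#\text{outgoing edges}-\#\text{incoming edges})+O(1),
\]
which is positive for large $c$. For the component adjacent to $\Delta$ we then take $R$ large. The singular fibres are irreducible, so the same applies to them, and there we can take $d\lambda$ to be a K\"ahler form near the critical point.

Extend these forms to nearby fibres and patch them with a partition of unity on $\hat P$, as in the argument of Thurston and Gompf \cite[Theorem 10.2.18]{GS}. Adding a large multiple of an area form of $\hat P$ to $d\lambda$ gives a symplectic form $\omega$. It is invariant on $\mathcal C$, where $-\iota_\xi\omega=dh$.

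Finally, let $\beta$ be a bump form as in Example \ref{ex:trans}, supported in a non-separating annulus in the interior of $Q_p$. There is a closed one-form $\nu$ on $F_0^\circ$ which equals $d\theta$ near the two ends of the handle $e_g$ and vanishes near the other boundary circles. The closed form $\beta\wedge\nu$ on $F_0^\circ\times Q_p$ extends by zero to $X$. For small $\varepsilon>0$ the form $\omega+\varepsilon\beta\wedge\nu$ is symplectic and invariant on $\mathcal C$. Its associated one-form is $dh+\varepsilon\beta$, where $\beta$ is placed on the copy of $Q_p$ in $S$ belonging to $e_g$. This form is transitive on $Y_0$ by Example \ref{ex:trans}.
\end{proof}

\subsection{Correcting the topology}
We need to know which loops lie on $\Sigma_p$, and that the spheres $F_i$ have duals.

\begin{lemma}\label{lem:loops}
The free group $\pi_1(Z_0)$ has a basis whose elements are freely homotopic in $N^*$ to loops in $\Sigma^\circ$. Moreover, $\pi_1(\Sigma^\circ)$ surjects onto the quotient $\pi_1(N)$ of $\pi_1(N^*)$ by the normal closure of $\pi_1(Z_0)$.
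\end{lemma}

\begin{proof}
For $j\geq4$ let $e_j^+$ and $e_j^-$ be the boundary circles of $\Sigma^\circ$ at the head and tail of $e_j$. They lie in $B_0\times S^1$. Suppose $u_i$ takes $e_j$ to $e_l$, with $j,l\geq4$. Then the corresponding tube gives paths in $\Sigma^\circ$ from $e_j^\pm$ to $e_l^\pm$.

Push such a path out to the boundary of the disc bundle, on the side $h=\pm1$. It then lies in the three-sphere $\partial(B\times\delta_i)\subset N^*$, where $B\supset B_0$ is the ball obtained by removing the handles of the cut system from $V$. So does the lift of $\delta_i$ to $Z_0$. Hence these two paths are homotopic through paths with endpoints in $B_0\times S^1$.

Closing up the arcs $\delta_i$ along $\partial_+P\setminus\{t_0\}$ gives a basis of $\pi_1(Z_0)$. Each $u_i$ fixes some $e_j$ with $j\geq4$. Closing up the corresponding path along $e_j^+$ proves the first statement.

In the quotient, $Z_0\cup B_0\times S^1$ has trivial fundamental image, so it can serve as a base point, and the paths above become trivial. The elements $\sigma_{4j}$ thus give trivial paths in $\Sigma^\circ$ from $e_4^\pm$ to $e_j^\pm$. The edge $e_j$ over $t_0$ is a path from $e_j^-$ to $e_j^+$ representing $x_j$. Since $x_4=1$, every $x_j$ with $j\geq4$ is represented by a loop in $\Sigma^\circ$. These elements generate $\pi_1(N)$ by Proposition \ref{prop:decomp}.
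\end{proof}

If $Z\subset N^\circ$ is a surface with boundary $\{\mathrm{pt}\}\times S^1\subset F_i\times S^1$, write $\hat Z=Z\cup(\{\mathrm{pt}\}\times Q_p)$. For instance $\hat Z_0$ has self-intersection zero.

\begin{lemma}\label{lem:duals}
For $i=1,2$ there is a connected oriented surface $Z_i\subset N^\circ$ with boundary $\{\mathrm{pt}\}\times S^1\subset F_i\times S^1$. For one of the two gluings of $F_2\times Q_p$, we can arrange that $\hat Z_1$ and $\hat Z_2$ have even self-intersection.
\end{lemma}

\begin{proof}
Outside the disc bundle over $\Sigma^\circ$, the manifold $N^\circ$ is part of $X_P$. The vertical tangent bundle there is trivialized by $\xi$ along the boundary of the disc bundle. So it extends to a complex line bundle $\Lambda$ on $N^\circ$ with $c_1(\Lambda)(F_i)=\chi(F_i^\circ)$. This number is $-1$ for $F_1$ and $0$ for $F_2$.

The base $D_0\cup P$ is parallelizable, so $w_2(N^\circ)$ and $c_1(\Lambda)$ agree modulo $2$ on the complement of $\Sigma^\circ$. As $\Sigma^\circ$ is connected, their difference is either zero or the dual of $\Sigma^\circ$. Evaluating on $F_1$, which has trivial normal bundle, shows that it is the latter. Hence $c=c_1(\Lambda)+\mathrm{PD}[\Sigma^\circ]$ is an integral lift of $w_2(N^\circ)$, with $c(F_1)=0$ and $c(F_2)=\pm2$.

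The closed oriented manifold $N^*$ also has an integral lift $c_0$ of $w_2$, and $c_0$ vanishes on each $F_i=\partial B_i$. Then $c-c_0=2y$ for some $y\in H^2(N^\circ;\zz)$, with $y(F_1)=0$ and $y(F_2)=\pm1$. Subtracting a multiple of the dual of $Z_0$, we may assume $y(F_0)=0$. Let $Z_2$ be a surface dual to $y$, with boundary over a marked point of $F_2$. The two gluings give self-intersections of $\hat Z_2$ that differ by one, and we pick the even one.

Finally let $Z_1$ represent $[\Sigma^\circ]+a[Z_2]+b[Z_0]$, with integers $a$ and $b$ chosen so that this class meets neither $F_0$ nor $F_2$. Modulo the classes $F_i$ we have $\hat Z_1=\Sigma_p+a\hat Z_2+b\hat Z_0$. All these classes have even square, so $\hat Z_1$ does too.
\end{proof}

\begin{proposition}\label{prop:three}
We have $N\#3(S^2\times S^2)=X\cup U$, where $X$ is symplectic with transitive boundary and $U$ is a connected semi-free circle manifold. The fixed set of $U$ is a connected surface $\Sigma'\#nT^2$ of self-intersection $-4$. Here $n\geq\operatorname{genus}(\Sigma')+4$, and all loops in the $n$ torus summands are null-homotopic in $X\cup U$.
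\end{proposition}

\begin{proof}
Fix $q\geq1$ at least as large as the genera of $Z_0,Z_1,Z_2$, and let $p\geq q$. Regard $Q_p$ as $Q_q$ with $p-q$ extra handles. Choose maps $j_i\colon Q_p\to Z_i$ which are the identity on the boundary and collapse the extra handles. Consider the following loops in $M_p$:
\begin{enumerate}
\item[(I)] the standard generators of the extra handles in each $F_i\times Q_p$;
\item[(II)] the basis of $\pi_1(Z_0)$ from Lemma \ref{lem:loops};
\item[(III)] the loops $a\,j_i(a)^{-1}$, for $a$ a standard generator of $\pi_1(Q_q)$ in $F_i\times Q_p$.
\end{enumerate}

\textbf{Surgery along these loops gives $N\#3(S^2\times S^2)$.} Surgery along the three spheres $F_i$ turns $M_p$ into $N^*\#6p(S^1\times S^3)$, by the argument of Lemma \ref{lem:Nstar} with a ball in place of $V$. By (S1), surgery along (I)--(III) turns this manifold into $N$.

We recover the spheres $F_i$ by surgery along three circles. The $i$-th circle is homotopic to $w\,j_i(w)^{-1}$, up to orientation, where $w$ is the product of commutators representing $\partial Q_p$. So it has become null-homotopic. Also, the homomorphism from $\pi_1(\hat Z_i)$ to the fundamental group now factors through the free group $\pi_1(Z_i)$. By Hopf's theorem the class of $\hat Z_i$ is spherical. It has even square by Lemma \ref{lem:duals}, and $\hat Z_i\cdot F_j=\pm\delta_{ij}$. Now apply (S2).

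\textbf{The surgeries can be made along curves on $\Sigma_p$.} Each $F_i$ has at least two marked points. For each extra handle we can therefore represent its two generators on two different sheets of $F_i\times Q_p$, and perform the surgeries (I) as in (S3). The surface becomes the connected sum of $\Sigma_q$ with $(2g-2)(p-q)$ tori, one for each extra handle on each of the remaining sheets. All loops in these tori are null-homotopic in the new manifold.

The loops (II) can be represented on $\Sigma_q$ by Lemma \ref{lem:loops}. The loops (III) matter only up to homotopy in the manifold obtained by surgery along (I) and (II). The fundamental group of that manifold is generated by $\pi_1(N)$ and by loops in the sheets. By Lemma \ref{lem:loops} again, $\pi_1(\Sigma_q)$ surjects onto it, so (III) can be represented on $\Sigma_q$ as well. We choose all these representatives in general position and independently of $p$.

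A connected sum with a torus can be made at any point of a connected surface. We use one of our tori as a bridge at each double point, and let each loop run once over one further torus. This makes the loops simple, disjoint and jointly non-separating. It does not change their homotopy classes in the four-manifold, and it uses a number of tori independent of $p$.

Perform the remaining surgeries as in (S3). They all take place inside the disc bundle over $\Sigma_p$, which becomes $U$, and they leave $X$ untouched. The genus of $\Sigma'$ does not depend on $p$, while the number $n$ of unused tori grows with $p$. Take $p$ large and apply Lemma \ref{lem:sympl}.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{th:main}
Let $N$ be any closed connected orientable four-manifold. Then $N\#4(S^2\times S^2)$ admits a generalized complex structure if and only if it admits an almost complex structure. Both exist if $b_2^+(N)-b_1(N)$ is odd for some orientation of $N$.
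\end{theorem}

\begin{proof}
Generalized complex manifolds are almost complex. On a closed connected almost complex four-manifold, $b_2^+-b_1$ is odd \cite[Theorem 1.4.13]{GS}, and four stabilizations do not change this parity. So it suffices to construct the structure when $N$ is oriented with $b_2^+(N)-b_1(N)$ odd. Take the decomposition of Proposition \ref{prop:three}.

Suppose first that the fixed surface has even genus $2G$. Then $2\le G\le n$. Choose a separating curve which cuts off $G$ of the $n$ tori. It is null-homotopic. Perform surgery along it as in (S3), so that the component $C$ formed by these tori has self-intersection $-2$. The other component also has genus $G$ and self-intersection $-2$.

The class of $C$ is spherical, since $\pi_1(C)$ has trivial image, and $C$ meets the belt sphere once. By (S2) the new manifold is $N\#4(S^2\times S^2)$. By Theorem \ref{th:filling} and Lemma \ref{lem:gcs} it is generalized complex.

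Suppose now that the genus is odd. The circle acts on $S^1\times S^3\subset S^1\times\cc^2$ by rotating one complex coordinate, and the fixed set is a torus of self-intersection zero. An equivariant connected sum of $U$ with this manifold raises the genus of $\Sigma'$ by one. The previous argument then gives a symplectic form with poles on
\[
N\#(S^1\times S^3)\#4(S^2\times S^2),
\]
inducing its orientation. So this oriented manifold is almost complex. But it has $b_2^+-b_1$ even, so this case does not occur.
\end{proof}

The anticanonical section of the resulting structure vanishes to order $G$ along the two fixed surfaces, and transversely along finitely many tori. If $b_1(N)=0$ then the twisting three-form is exact, and a $B$-field transformation removes it.

\section{Examples}\label{sec:examples}

In this section we collect some consequences of Theorem \ref{th:main}.

\begin{corollary}\label{cor:all}
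Let $N$ be a closed connected oriented four-manifold. Then $N\#k(S^2\times S^2)$ is generalized complex for every $k\geq4$ such that $k+b_2^+(N)-b_1(N)$ is odd. In particular this holds for $k=4$ or for $k=5$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{th:main} to $N\#(k-4)(S^2\times S^2)$.
\end{proof}

For instance, $N$ may be a hyperbolic manifold, a complex surface with its orientation reversed, or a simply connected manifold with an arbitrary smooth structure. In the last case we do not need to know how many stabilizations make the smooth structure standard.

\begin{corollary}\label{cor:euler}
Every finitely presented group $\pi$ is the fundamental group of a closed generalized complex four-manifold with Euler characteristic at most $q(\pi)+10$, where $q(\pi)$ is the least Euler characteristic of a closed oriented smooth four-manifold with fundamental group $\pi$.
\end{corollary}

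\begin{proof}
Apply Corollary \ref{cor:all} to a manifold realizing $q(\pi)$. Each stabilization preserves the fundamental group and adds $2$ to the Euler characteristic.
\end{proof}

\begin{example}
Let $n-\ell$ be odd. The manifold $\#n(S^2\times S^2)\#\ell(S^1\times S^3)$ is generalized complex for $n\geq4$. So is $\#n\,\cc P^2\#m\,\overline{\cc P^2}\#\ell(S^1\times S^3)$ for $n,m\geq4$ and $n+m\geq9$, since it splits off four copies of $S^2\times S^2$. These are members of the two families of \cite{CKW}, now with arbitrarily negative Euler characteristic. The same conclusion holds after connected sum with any closed oriented four-manifold for which $b_2^+-b_1$ is even.
\end{example}

\end{document}
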